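# The exact threshold for singular solutions of the two-dimensional Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the $L^2$ endpoint for the unforced steady Navier–Stokes equations in two dimensions: every weak solution in $L^2_{\rm loc}$ is smooth. Conversely, nontrivial steady paraproduct solutions on $\mathbb T^2$ exist in every rearrangement-invariant space and every Besov space that is not contained in $L^2$. The regularity theorem rests on a cancellation that time dependence can destroy. Using this, we construct nonzero time-periodic solutions in $C_tL^2(\mathbb T^2)$, so unconditional uniqueness fails in that class.

## 1. Introduction

We study
$$-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0, \tag{1}$$
and
$$\partial_tu-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=0,\qquad \operatorname{div}u=0. \tag{2}$$
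A *weak solution* is a divergence-free field in $L^2_{\rm loc}$ that satisfies the equation against divergence-free test fields. The torus $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ carries normalized measure.

We use the Littlewood–Paley projections of [ABGN]. For $j\ge0$, $P_j$ has multiplier $\varphi(2^{-j}|k|)$, where $\varphi\ge 0$ is smooth, supported in $[6/7,2]$ and equal to $1$ on $[1,12/7]$. These multipliers sum to $1$ for $|k|\ge1$.

Following [ABGN], a mean-zero divergence-free distribution $u$ is a *paraproduct solution* of (1) if
$$\sum_{j,j'}\|P_ju\otimes P_{j'}u\|_{\dot H^{s}}<\infty$$
for some $s$, and (1) holds with $u\otimes u$ defined, modulo constants, by this series. A paraproduct solution in $L^2$ is a weak solution, because $\sum_{j\le J}P_ju\to u$ in $L^2$.

### Previous results

- Lemarié-Rieusset [LR] constructed nontrivial solutions of (1) in $H^{-1}\cap BMO^{-1}(\mathbb T^2)$. He showed that there are none in $L^{2,1}$.
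- Ashkarian, Bhargava, Gismondi and Novack [ABGN] constructed paraproduct solutions in $\bigcap_{0<\epsilon<1}L^{2-\epsilon}\cap\dot H^{-\epsilon}$. They left the case $u\in L^2$ open.
- Cheskidov and Hou [CH] obtained solutions lying in all $L^p$ with $p<2$ and all $B^s_{p,q}$ with $s<0$. They excluded nontrivial solutions in $L^2\cap B^{-1}_{\infty,1}$.
- Nontrivial steady $L^2$ solutions exist in dimensions $d\ge4$ (Luo [Lu]) and $d=3$ (Zhao [Z]). On $\mathbb R^2$, Fujii [F2] proved non-uniqueness in $L^2$ with a suitable force in $\dot H^{-2}$.
- For (2), uniqueness holds in $C_tL^d$ when $d\ge3$ [FLT, LM], and in $C_tL^{2,1}(\mathbb T^2)$ [LR]. The two-dimensional class $C_tL^2$ is sometimes quoted as a uniqueness class, but the proofs in [FLT, LM] need $d\ge3$. The question is recorded as open in [LR] and [CH].

### New results

**Theorem A.** *Every weak solution $u\in L^2_{\rm loc}(\Omega)$ of (1) on an open set $\Omega\subset\mathbb R^2$ is smooth. In particular, the only mean-zero solution in $L^2(\mathbb T^2)$ is $u=0$.*

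Below, "r.i. space" means a rearrangement-invariant Banach function space on $\mathbb T^2$ in the sense of [BS].

**Theorem B.** *Let $(Y_q)_{q>2}$ be one of the following families:*

1. *$Y_q=X\cap B^0_{\infty,q}$, where $X$ is any r.i. space with $X\not\subset L^2$;*
2. *$Y_q=B^1_{1,q}$.*

*For every mean-zero divergence-free trigonometric polynomial $u_0$, every $q_0>2$ and every $\epsilon>0$, there is a paraproduct solution $u\in\bigcap_{q>2}Y_q$ of (1) with $\|u-u_0\|_{Y_{q_0}}<\epsilon$.*

For example, the r.i. space with norm $\sup_{0<s<1}(s\log(e/s))^{1/2}f^{**}(s)$ gives nonzero solutions in
$$\bigcap_{q>2}\big(L^{2,q}\cap B^0_{\infty,q}\big).$$
This class is strictly smaller than those of [ABGN] and [CH]. Together, the two theorems give a complete classification.

**Corollary.** *Let $E$ be an r.i. space or a Besov space $B^s_{p,q}(\mathbb T^2)$, with $s\in\mathbb R$ and $1\le p,q\le\infty$. Then $E$ contains a nonzero paraproduct solution of (1) if and only if $E\not\subset L^2$.*

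*Proof.* Only existence in the Besov case needs comment. Put $s_p=\max(0,2/p-1)$. If $B^s_{p,q}\not\subset L^2$, then either $s<s_p$, or $s=s_p$ and $q>2$. For some $q'>2$, the space therefore contains $B^0_{\infty,q'}$ if $p\ge2$, and $B^1_{1,q'}$ if $p\le2$. ∎

Finite energy can nevertheless be reached if "steady" is relaxed to "time-periodic".

**Theorem C.** *For every sufficiently large $L$ there is a mean-zero weak solution $u$ of (2) on $\mathbb R\times\mathbb T^2$, $2\pi$-periodic in time, such that*
$$u\in C(\mathbb R;L^{2,q}),\qquad \sup_t\|u(t)\|_{L^{2,q}}\le C_qL^{1/q-1}\qquad(1<q\le2),$$
*and $u(t)\notin H^s$ for every $t$ and every $s>0$. Consequently, for every $T>0$, uniqueness for (2) fails in $C([0,T];L^2(\mathbb T^2))$, and in $C([0,T];L^{2,q})$ for every $q>1$, for some arbitrarily small data.*

Thus the uniqueness theorem of [LR] in $C_tL^{2,1}$ is sharp in the Lorentz scale. The solutions of Theorem C are not Leray–Hopf solutions.

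### Sources of ideas

Theorem A combines uniqueness by duality, as in [LM], with an $L^\infty\cap\dot H^1$ estimate in the spirit of Wente [W]. Theorem B uses the $\dot H^{-2}$ iteration of [ABGN], together with Riesz products of Salem–Zygmund type. Spreading energy over many scales to reach $q>2$ is a known device; compare [F1]. Theorem C is inspired by singular solutions of the doubly critical heat equation [Te, Ta]. Moving singularities for forced Navier–Stokes flows appear in [KZ], and dyadic amplitudes of size $1/j$ appear in the linear problem of [F2].

## 2. Proof of Theorem A

Write $z=x_1+ix_2$, $\partial=\frac12(\partial_1-i\partial_2)$ and $\bar\partial=\frac12(\partial_1+i\partial_2)$. Identify $u$ with $U=u_1+iu_2$. Then
$$2\partial U=\operatorname{div}u+i\operatorname{curl}u,\qquad \nabla p=2\bar\partial p,\qquad \operatorname{div}(u\otimes u)=\partial(U^2)+\bar\partial|U|^2. \tag{3}$$
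Taking the curl of (1) gives
$$\Delta\partial U=i\operatorname{Im}\partial^2(U^2). \tag{4}$$

Let $\Gamma_n(re^{i\theta})=r^{-1}e^{in\theta}$. We use only the two odd kernels $\Gamma_{-1}=1/z$ and $\Gamma_3=z/\bar z^2$. For compactly supported $\mu\in L^1(\mathbb R^2;\mathbb C)$, define the real-linear operator
$$K\mu=\frac1{8\pi}\big(\Gamma_{-1}*\mu+\Gamma_3*\bar\mu\big).$$
In distributions, $\partial\Gamma_{-1}=-\mathrm{p.v.}\,z^{-2}$, $\partial\Gamma_3=\mathrm{p.v.}\,\bar z^{-2}$ and $\Delta\Gamma_{-1}=4\pi\partial\delta_0$. Hence $\partial K\mu=\frac i{4\pi}\operatorname{Im}(\partial\Gamma_{-1}*\mu)$, and
$$\Delta\partial K\mu=i\operatorname{Im}\partial^2\mu. \tag{5}$$

The operator $K$ does not map $L^1$ into $L^2_{\rm loc}$. It does, however, control the quantity
$$[b]=\sup_{y\in\mathbb R^2}\ \max_{n\in\{-1,3\}}\int_0^\infty\Big|\int_0^{2\pi}b(y+re^{i\theta})e^{in\theta}\,d\theta\Big|\,dr .$$

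**Lemma 1.** $[K\mu]\le C\|\mu\|_1$.

*Proof.* By Fubini's theorem it suffices to bound $\int_0^\infty|I(r)|\,dr$ uniformly in $\zeta\neq0$, where
$$I(r)=\int_0^{2\pi}\Gamma_{n'}(re^{i\theta}-\zeta)e^{in\theta}\,d\theta,\qquad n,n'\in\{-1,3\}.$$
The range $r<2|\zeta|$ contributes at most
$$\int_{|x|<2|\zeta|}|x|^{-1}|x-\zeta|^{-1}dx=C.$$
Since $n+n'\in\{-2,2,6\}$ is never zero, $\int_0^{2\pi}\Gamma_{n'}(re^{i\theta})e^{in\theta}d\theta=0$. Subtracting this integral gives $|I(r)|\le C|\zeta|r^{-2}$ for $r\ge2|\zeta|$. That range therefore also contributes at most $C$. ∎

Put $\|\phi\|_Z=\|\phi\|_{L^\infty(\mathbb R^2)}+\|\nabla\phi\|_{L^2(\mathbb R^2)}$.

**Lemma 2.** *If $b\in L^2$ has compact support, $\phi$ is smooth and $n\in\{-1,3\}$, then*
$$\|\Gamma_n*(b\phi)\|_Z\le C(\|b\|_2+[b])\|\phi\|_Z .$$

*Proof.* The gradient bound follows from $|\widehat\Gamma_n(\xi)|\le C|\xi|^{-1}$ and Plancherel's theorem.

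For almost every $y$ the convolution converges absolutely, and
$$\Gamma_n*(b\phi)(y)=-\int_0^\infty\!\!\int_0^{2\pi}(b\phi)(y+re^{i\theta})e^{in\theta}\,d\theta\,dr.$$
Let $\phi_r$ be the mean of $\phi$ on the circle of radius $r$ about $y$, and write $\phi=\phi_r+(\phi-\phi_r)$. The first part contributes at most $[b]\|\phi\|_\infty$. By Cauchy–Schwarz and Wirtinger's inequality on each circle, the second contributes at most
$$\|b\|_2\Big(\iint|\phi-\phi_r|^2\,\frac{d\theta\,dr}r\Big)^{1/2}\le\|b\|_2\|\nabla\phi\|_2.\qquad∎$$

Let $B_r$ be the disc of radius $r$ about the origin.

**Lemma 3.** *There is $\varepsilon_0>0$ with the following property. If $b$ is supported in $B_1$, $\|b\|_2+[b]\le\varepsilon_0$, and $v\in L^2(B_2)$ satisfies $v=K(bv)$ in $B_2$, then $v=0$.*

*Proof.* Let $\nu=bv\in L^1$, and set
$$N=\sup\Big\{\Big|\int\nu\phi\Big|:\phi\in C^\infty(\mathbb R^2;\mathbb C),\ \|\phi\|_Z\le1\Big\}.$$
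Then $N\le\|\nu\|_1<\infty$.

Let $\rho_\delta$ be a nonnegative even mollifier. Since $K\nu=v\in L^2(B_2)$, we have $\rho_\delta*K\nu\to v$ in $L^2(B_1)$. The functions $\rho_\delta*|\Gamma_n|$ are bounded, so Fubini's theorem gives
$$\begin{aligned}\int\nu\phi&=\lim_{\delta\to0}\int b\phi\,(\rho_\delta*K\nu)\\&=-\frac1{8\pi}\lim_{\delta\to0}\int\Big(\nu\;\rho_\delta*\Gamma_{-1}*(b\phi)+\bar\nu\;\rho_\delta*\Gamma_3*(b\phi)\Big).\end{aligned}$$
Mollification and conjugation do not increase $\|\cdot\|_Z$. Lemma 2 therefore yields $N\le C\varepsilon_0N$. For small $\varepsilon_0$ this forces $\nu=0$, and hence $v=0$. ∎

*Proof of Theorem A.* Fix $x_0\in\Omega$. After replacing $U$ by $rU(x_0+r\,\cdot)$ with $r$ small, we may assume that $U$ solves (4) in $B_2$ and that $\varepsilon=\|U\|_{L^2(B_2)}\le1$ is as small as we wish.

Let $\mu=\mathbf 1_{B_2}U^2$. By (4) and (5), $h=U-K\mu$ is biharmonic in $B_2$. Thus
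$$\|h\|_{L^\infty(B_1)}\le C\|h\|_{L^1(B_2)}\le C\varepsilon.$$
For real $\eta\in C_c^\infty(B_1)$, the commutator $\eta K-K\eta$ has kernels bounded by $C\|\nabla\eta\|_\infty$. Setting $g_\eta=\eta h+\eta K\mu-K(\eta\mu)$, we obtain
$$\eta U=K(\eta U^2)+g_\eta\quad\text{on }\mathbb R^2,\qquad \|g_\eta\|_\infty\le C_\eta\varepsilon. \tag{6}$$

Fix real $\eta,\chi\in C_c^\infty(B_1)$ with $\eta=1$ on $B_{1/2}$ and $\chi=1$ on $\operatorname{supp}\eta$. Put $b=\chi U$ and $v=\eta U$. The circles about a given point that meet $B_1$ have radii in an interval of length at most $2$. So (6), applied to $\chi$, and Lemma 1 give
$$[b]\le[K(\chi U^2)]+4\pi\|g_\chi\|_\infty\le C\varepsilon.$$

Equation (6) also says that $v=K(bv)+g_\eta$. By the Hardy–Littlewood–Sobolev inequality,
$$\|K(bf)\|_4\le C\|bf\|_{4/3}\le C\varepsilon\|f\|_{L^4(B_2)}.$$
For small $\varepsilon$, the contraction principle gives $\tilde v\in L^4(B_2)$ with $\tilde v=K(b\tilde v)+g_\eta$ in $B_2$. Lemma 3 applied to $v-\tilde v$ shows that $v=\tilde v$.

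Since $x_0$ was arbitrary, $u\in L^4_{\rm loc}(\Omega)$. Elliptic regularity for (4) shows that $U^2\in W^{m,p}_{\rm loc}$ implies $U\in W^{m+1,p}_{\rm loc}$ for $1<p<\infty$. So $U\in H^1_{\rm loc}$, then $U\in W^{1,p}_{\rm loc}$ for all $p<\infty$, and by induction $U$ is smooth. On $\mathbb T^2$, testing (1) with $u$ now gives $\nabla u=0$. ∎

## 3. Proof of Theorem B

In this section $\|\cdot\|$ denotes the $\dot H^{-2}$ seminorm. It vanishes on constants and is bounded by $C\|\cdot\|_1$. Put
$$R(u)=u\otimes u-\nabla u-\nabla u^T,\qquad \mathcal N(u)=\sum_{j,j'}\|P_ju\otimes P_{j'}u\|.$$
For a function $g$ on $\mathbb T$, let $\|g\|_X$ be the norm of $g(x_1)$. By equimeasurability, this is also the norm of $g(\ell\cdot x)$ for every $\ell\in\mathbb Z^2\setminus\{0\}$. For $j\geq0$, define $g_j$ by $\hat g_j(m)=\varphi(5\cdot2^{-j}|m|)\hat g(m)$.

**Lemma 4.** *Let $X\not\subset L^2$ be an r.i. space, $q>2$ and $\eta>0$. There is a real mean-zero trigonometric polynomial $g$ on $\mathbb T$ with*
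$$\|g\|_2=1,\qquad\|g\|_X+\big\|(\|g_j\|_\infty)_j\big\|_{\ell^q}<\eta.$$

*Proof.* Take $0\le f=f(x_1)\in X\setminus L^2$. The Fejér means of the truncations of $f$ have $X$-norm at most $\|f\|_X$, and their $L^2$ norms are unbounded. So there is a real trigonometric polynomial $\rho$ with $\|\rho\|_2=1$ and $\|\rho\|_X<\eta/12$.

Let $\Lambda=100(1+\deg\rho)$ and, for $0\le m\le N$, put
$$\Pi_m(y)=\prod_{l=1}^m\big(1+iN^{-1/2}\cos\Lambda^ly\big).$$
Then $1\le|\Pi_m|\le\sqrt e$. Write
$$H=\rho(\Pi_N-1)=\sum_{m=1}^Nd_m,\qquad d_m=iN^{-1/2}\rho\,\Pi_{m-1}\cos\Lambda^my.$$
The degree of $\rho\Pi_{m-1}$ is at most $\Lambda^m/10$. Hence $d_m$ has spectrum in $\{0.9\Lambda^m\le|n|\le1.1\Lambda^m\}$, and
$$\|d_m\|_2^2=\frac1{2N}\|\rho\Pi_{m-1}\|_2^2\ge\frac1{2N}.$$
Thus $\|H\|_2^2\ge1/2$, and one of $\operatorname{Re}H$, $\operatorname{Im}H$ has $L^2$ norm at least $1/2$. Let $g$ be that function, normalized in $L^2$.

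Since $|g|\le6|\rho|$, we have $\|g\|_X<\eta/2$. At most $3N$ of the $g_j$ are nonzero. Each involves only one $d_m$, so it is bounded by $CN^{-1/2}\|\rho\|_\infty$. The $\ell^q$ norm is therefore at most $CN^{1/q-1/2}\|\rho\|_\infty$, which is less than $\eta/2$ for large $N$. ∎

**Lemma 5.** *Let $u$ be a mean-zero divergence-free trigonometric polynomial, and let $q>2$, $\eta>0$, $J\in\mathbb N$. There is a mean-zero divergence-free trigonometric polynomial $w$, with $P_jw=0$ for $j\le J$, such that*
$$\|w\|_{Y_q}<\eta,\qquad\|R(u+w)\|<\eta,\qquad\mathcal N(u+w)<\mathcal N(u)+\|R(u)\|+\eta.$$

*Proof.* In each case we find a tensor $S$ with $\|S+R(u)\|<\eta/2$. We then construct fields $w$ depending on $\lambda=2^n$, with frequencies at least $\lambda$ and $\|w\|_{Y_q}<\eta$ for large $n$, such that
$$\|R(u+w)-R(u)-S\|\to0,\qquad\mathcal N(u+w)\to\mathcal N(u)+\|S\| \tag{7}$$
as $n\to\infty$. This proves the lemma.

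Let $\ell_1=(5,0)$, $\ell_2=(3,4)$, $\ell_3=(3,-4)$ and $e_\nu=\ell_\nu^\perp/5$. The tensors $e_\nu\otimes e_\nu$ form a basis of the symmetric matrices, in which $I$ has the positive coordinates $(14,25,25)/32$. So, for a large constant $c$, the coordinates of $cI-R(u)$ are smooth positive functions. The same holds for any sufficiently close basis.

*Case 1: $Y_q=X\cap B^0_{\infty,q}$.* Approximate the square roots of these coordinates uniformly by real trigonometric polynomials $a_\nu$, so that $S=\sum a_\nu^2e_\nu\otimes e_\nu$ satisfies $\|S+R(u)\|<\eta/2$. Take $g$ from Lemma 4 with a parameter $\eta'$, and let $G'=g$. Set
$$w=\frac1{5\lambda}\sum_\nu\nabla^\perp\big(a_\nu G(\lambda\ell_\nu\cdot x)\big).$$
The frequencies of $w$ have the form $\lambda m\ell_\nu+O(1)$, with $m\neq0$ in a fixed finite set. Thus, for large $n$, $P_{n+j}w=0$ unless $j$ lies in a fixed finite set of nonnegative integers. Uniformly in $x$,
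$$w=\sum_\nu a_\nu g(\lambda\ell_\nu\cdot x)e_\nu+O(\lambda^{-1}),\qquad P_{n+j}w=\sum_\nu a_\nu g_j(\lambda\ell_\nu\cdot x)e_\nu+O(\lambda^{-1}).$$
So $\|w\|_{Y_q}<\eta$ if $\eta'$ is small and then $n$ is large.

The vectors $\ell_\nu$ are pairwise independent. Therefore, weakly in $L^2$,
$$P_{n+j}w\rightharpoonup0,\qquad P_{n+j}w\otimes P_{n+j'}w\rightharpoonup\langle g_j,g_{j'}\rangle S.$$
Weak convergence in $L^2$ implies strong convergence in $\dot H^{-1}$ and $\dot H^{-2}$. In particular, $\nabla w$ and all products of a block of $u$ with a block of $w$ tend to zero in $\dot H^{-2}$. Since $\varphi\ge0$, the numbers $\langle g_j,g_{j'}\rangle$ are nonnegative, and their sum is $\|g\|_2^2=1$. This gives (7).

*Case 2: $Y_q=B^1_{1,q}$.* Choose real even fields $V_\nu\in C_c^\infty(\{1<|\xi|<12/7\})$ with $\xi\cdot V_\nu(\xi)=0$. By concentrating them near $\pm\frac3{10}\ell_\nu$ and normalizing, we make $M_\nu=\int V_\nu\otimes V_\nu$ close to $e_\nu\otimes e_\nu$.

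The map $x\mapsto\delta_x$ is continuous into $\dot H^{-2}$. Riemann sums for $cI-R(u)$ therefore give a finite sum $S=\sum_mc_m^2M_{\nu(m)}\delta_{x_m}$, with distinct points $x_m$, such that $\|S+R(u)\|<\eta/2$. Put
$$z_\lambda=\sum_mc_m\lambda^{-1}\sum_{k\in\mathbb Z^2}V_{\nu(m)}(k/\lambda)e^{ik\cdot(x-x_m)}.$$
This real divergence-free field occupies only the block $P_n$.

By Poisson summation, the $m$-th summand is bounded by $C\lambda(1+\lambda\operatorname{dist}(x,x_m))^{-3}$. So $\|z_\lambda\|_1\le C/\lambda$ and $\|z_\lambda\|_\infty\le C\lambda$, and products of different summands tend to zero in $L^1$. The Fourier coefficients of the tensor square of the $m$-th summand are uniformly bounded Riemann sums, which converge to those of $c_m^2M_{\nu(m)}\delta_{x_m}$. Hence $\|z_\lambda\otimes z_\lambda-S\|\to0$.

Take $w=N^{-1/2}\sum_{r=1}^Nz_{\lambda^r}$. Then $\|w\|_{B^1_{1,q}}\le CN^{1/q-1/2}<\eta$ for a fixed large $N$. Products of different $z_{\lambda^r}$, and their products with blocks of $u$, are $O(\lambda^{-1})$ in $L^1$. Also $\|\nabla w\|\le\lambda^{-1}\|w\|_2\to0$. This gives (7). ∎

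*Proof of Theorem B.* Choose $q_n\downarrow2$ with $q_n\le q_0$. For $n\ge1$, apply Lemma 5 to $u_{n-1}$ with $q=q_n$, $\eta=2^{-n}\epsilon$ and $J=J_n$, and set $u_n=u_{n-1}+w_n$. We choose $J_n$ strictly increasing and so large that $P_ju_{n-1}=0$ for $j>J_n$.

The sequence $u_n$ converges in every $Y_q$ with $q>2$, and its limit $u$ satisfies $\|u-u_0\|_{Y_{q_0}}<\epsilon$. Moreover $u_{n-1}=\sum_{j\le J_n}P_ju$. Since $\sum_n\|R(u_n)\|<\infty$, we get $\mathcal N(u)=\sup_n\mathcal N(u_n)<\infty$. Hence $u_n\otimes u_n$ converges in $\dot H^{-2}$ to the paraproduct $u\otimes u$. Finally,
$$\operatorname{div}(u_n\otimes u_n)-\Delta u_n=\operatorname{div}R(u_n)\to0,$$
so $u$ solves (1). ∎

## 4. Proof of Theorem C

The cancellation in Lemma 1 says that the flow $U$ generated by a point stress at rest has $U^2$ of zero angular mean. We show that a point stress moving along a rough path loses this cancellation. The flow can then supply its own stress.

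### 4.1. A moving point stress

For a small $\delta\in(0,1)$, fixed in Lemma 6, let
$$\gamma(t)=\delta\sum_{n\ge0}2^{-n}\cos(4^nt).$$
Then $|\gamma(t)-\gamma(t')|\le C\delta|t-t'|^{1/2}$.

Identify $k\in\mathbb Z^2$ with $k_1+ik_2=|k|e^{i\vartheta}$. We expand functions in the moving frame:
$$U(x,t)=\sum_kU_k(t)\,e^{ik\cdot x-ik_1\gamma(t)}. \tag{8}$$
All coefficients below are continuous and $2\pi$-periodic in $t$. The coefficients of $U^2$ are
$$Q_k=\sum_lU_lU_{k-l}.$$

In complex notation the Leray projection is
$$\widehat{\mathbb PF}(k)=\tfrac12\Big(\hat F(k)-\frac k{\bar k}\,\overline{\hat F(-k)}\Big).$$
By (3), equation (2) reads $\partial_tU-\Delta U=-\mathbb P\partial(U^2)$.

Suppose $\mu$ has coefficients $m_k$. The mean-zero periodic solution of $\partial_tU-\Delta U=-\mathbb P\partial\mu$ is divergence-free. Its coefficients are $(\mathcal Gm)_0=0$ and
$$(\mathcal Gm)_k(t)=-\frac i4\int_0^\infty e^{-|k|^2s+ik_1(\gamma(t)-\gamma(t-s))}\Big(\bar k\,m_k-\frac{k^2}{\bar k}\,\overline{m_{-k}}\Big)(t-s)\,ds. \tag{9}$$
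It therefore suffices to solve $U=\mathcal GQ$ in $C_t\ell^2$.

Let $W=\mathcal G1$ be the response to $m_k\equiv1$, and let $D_j=\{k:4^j\le|k|<4^{j+1}\}$.

**Lemma 6.** *For a suitable $\delta$, there are constants $0<c_0\le C_0$ such that*
$$\sigma_j(t):=\sum_{k\in D_j}W_k(t)W_{-k}(t)$$
*is real and lies in $[c_0,C_0]$ for all $j\ge0$ and all $t$.*

*Proof.* Fix $t$ and $r\ge1$. Let $s,s'$ be independent random variables with density $r^2e^{-r^2s}$ on $(0,\infty)$, and put $Y=\gamma(t-s)-\gamma(t-s')$. The Hölder bound gives $\mathbb EY^4\le C\delta^4r^{-4}$.

We claim that $\mathbb EY^2\ge c\delta^2r^{-2}$. Choose $n$ with $2^n\le r<2^{n+1}$, and put $h=\pi4^{-n}$. The second difference with step $h$ annihilates the terms of $\gamma$ of index greater than $n$. Hence
$$\gamma(x+h)-2\gamma(x)+\gamma(x-h)=-4\delta2^{-n}\big(\cos(4^nx)+E(x)\big),$$
where
$$|E|\le\sum_{m\ge1}2^m\sin^2(\pi4^{-m}/2)\le\pi^2/28<1/2 .$$
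On $[t-3h,t-h]$, the root mean square of $\cos(4^nx)$ is $2^{-1/2}>1/2$. Second differences also annihilate constants. So, for every constant $a$,
$$\int_{t-4h}^t|\gamma-a|^2\ge c\,\delta^24^{-n}h.$$
The density of $s$ is at least $c/h$ on $[0,4h]$. Since $\mathbb EY^2$ is twice the variance of $\gamma(t-s)$, the claim follows.

Now consider the even function
$$F_r(\kappa)=\big|\mathbb Ee^{-i\kappa\gamma(t-s)}\big|^2=\mathbb E\cos(\kappa Y).$$
If $\delta$ is a small absolute constant, then for $0\le\kappa\le r$,
$$-F_r'(\kappa)=\mathbb E[Y\sin\kappa Y]\ge\kappa\,\mathbb EY^2-\tfrac16\kappa^3\,\mathbb EY^4\ge c\delta^2\kappa r^{-2}. \tag{10}$$

Since $\bar k-k^2/\bar k=-2i|k|e^{i\vartheta}\sin2\vartheta$, formula (9) gives
$$W_kW_{-k}=-\frac{e^{2i\vartheta}\sin^22\vartheta}{4|k|^2}F_{|k|}(k_1).$$
In the sum over $D_j$, the imaginary parts cancel under $k_2\mapsto-k_2$. Exchanging $k_1$ and $k_2$ reverses the sign of $\cos2\vartheta=(k_1^2-k_2^2)/|k|^2$. Using this and then integrating (10), we obtain
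$$\sigma_j=\sum_{k\in D_j}\frac{\cos2\vartheta\,\sin^22\vartheta}{8|k|^2}\big(F_{|k|}(k_2)-F_{|k|}(k_1)\big)\ge c\delta^2\sum_{k\in D_j}\frac{\cos^22\vartheta\,\sin^22\vartheta}{|k|^2}.$$
The last sum is positive for each $j$, because $4^j(2,1)\in D_j$. As $j\to\infty$ it converges to a positive integral. This proves the lower bound. The upper bound follows from $|W_k|\le|k|^{-1}$. ∎

### 4.2. Linear and quadratic estimates

For $L\ge1$ put $\langle k\rangle=\max(1,|k|)$ and $\tau_k=L+\log_4\langle k\rangle$. For real $R\ge1$ put $\tau_R=L+\log_4R$. **All constants below are independent of $L$.** Dyadic summation gives, for $p=1,2$,
$$\sum_{|l|\le R}\frac1{\langle l\rangle\tau_l^p}\le\frac{CR}{\tau_R^p},\qquad\sum_{|l|\ge R}\frac1{|l|^3\tau_l^2}\le\frac C{R\tau_R^2},\qquad\sum_{|l|\ge R}\frac1{|l|^2\tau_l^2}\le\frac C{\tau_R}. \tag{11}$$
For the first bound, use $\tau_R/\tau_l\le1+\log_4(R/\langle l\rangle)$.

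Call a family $(m_k)$ *symmetric* if $m_{(-k_1,k_2)}=\overline{m_k}$. Both $\mathcal G$ and the map $U\mapsto Q$ preserve symmetry. Let $\mathcal S_M$ be the set of symmetric families with $U_0=0$ such that, for all $k,t,t'$ and all unit lattice vectors $e$,
$$|U_k|\le\frac M{\langle k\rangle\tau_k},\qquad|U_{k+e}-U_k|\le\frac M{\langle k\rangle^2\tau_k},\qquad|U_k(t)-U_k(t')|\le\frac{M|t-t'|^{1/2}}{\tau_k}. \tag{12}$$
By (11) and the Arzelà–Ascoli theorem, $\mathcal S_M$ is a nonempty compact convex subset of $C(\mathbb R/2\pi\mathbb Z;\ell^2)$.

**Lemma 7.** *There is an absolute constant $C_1$ with the following property. If $m$ is symmetric and*
$$|m_k|\le \frac A{\tau_k},\qquad |m_{k+e}-m_k|\le \frac A{\langle k\rangle\tau_k},$$
*then $\mathcal Gm\in\mathcal S_{C_1A}$.*

*Proof.* The first bound in (12) is immediate from (9). It implies the second when $|k|\le2$.

For $|k|>2$, regard the two kernels in (9) as functions of $k\in\mathbb R^2$. On the segment $[k,k+e]$ their gradients are bounded by
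$$C(1+|k|^2s+|k|\sqrt s)\,e^{-|k|^2s/4},$$
whose integral in $s$ is at most $C|k|^{-2}$. Together with the hypotheses on $m$, this gives the second bound.

For $k\ne0$, the function $V_k=e^{-ik_1\gamma}(\mathcal Gm)_k$ satisfies $|V_k|\le CA/(|k|\tau_k)$. Its differential equation gives $|V_k'|\le CA|k|/\tau_k$. Hence $|V_k(t)-V_k(t')|\le CA\tau_k^{-1}|t-t'|^{1/2}$. The phase $e^{ik_1\gamma}$ changes by at most $C|k||t-t'|^{1/2}$, so the third bound follows. ∎

Given a real constant $a_0$ and $U\in\mathcal S_M$, define
$$m_k=a_0+Q_k-Q_0,\qquad a_j(t)=a_0-\sum_{|l|<4^j}U_l(t)U_{-l}(t). \tag{13}$$
By symmetry, each $a_j$ is real.

**Lemma 8.** *For $U\in\mathcal S_M$ and all $k$,*
$$|m_{k+e}-m_k|\le\frac{CM^2}{\langle k\rangle\tau_k^2}. \tag{14}$$
*For $k\in D_j$ and all $t,t'$,*
$$|m_k(t')-a_j(t)|\le\frac{CM^2}{\tau_k^2}\big(1+|k||t-t'|^{1/2}\big). \tag{15}$$

*Proof.* We have
$$m_{k+e}-m_k=\sum_lU_{k-l}(U_{l+e}-U_l).$$
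For $|k|\le10$, (12) bounds this by $CM^2L^{-2}$, which suffices. Let $|k|>10$. The range $|l|>2|k|$ is controlled by the second sum in (11). The range $|k|/2<|l|\le2|k|$ contributes at most
$$\frac{CM}{|k|^2\tau_k}\sum_{|l'|\le3|k|}|U_{l'}|\le\frac{CM^2}{|k|\tau_k^2}.$$
On $|l|\le|k|/2$, sum by parts. This produces $\sum_{|l|\le|k|/2}U_l(U_{k+e-l}-U_{k-l})$, which obeys the same bound, and $O(|k|)$ boundary terms of size $O(M^2|k|^{-2}\tau_k^{-2})$. This proves (14).

For $k\in D_j$, at a fixed time,
$$m_k-a_j=\sum_{|l|\le4|k|}U_lU_{k-l}-\sum_{4^j\le|l|\le4|k|}U_lU_{-l}+\sum_{|l|>4|k|}U_l(U_{k-l}-U_{-l}).$$
Each of the three sums is $O(M^2\tau_k^{-2})$:

- In the first, both indices have modulus at most $5|k|$ and one has modulus at least $|k|/2$. Apply the first bound in (11).
- The second has $O(|k|^2)$ terms of size $O(M^2|k|^{-2}\tau_k^{-2})$.
- In the third, summing (12) along a shortest lattice path gives $|U_{k-l}-U_{-l}|\le CM|k|/(|l|^2\tau_l)$. Apply the second bound in (11).

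Finally,
$$|a_j(t)-a_j(t')|\le\sum_{|l|<4^j}\frac{2M^2|t-t'|^{1/2}}{\langle l\rangle\tau_l^2}\le\frac{CM^2|k|}{\tau_k^2}|t-t'|^{1/2}.$$
This proves (15). ∎

### 4.3. The fixed point

Fix
$$\alpha=\frac1{2C_0},\qquad\beta=\frac2{c_0},\qquad A=2\beta,\qquad M=C_1A.$$
Constants may now depend on these numbers. Take $L$ large and set $a_0=\beta/L$.

Let $\Theta_k$ be the nearest-point projection of $\mathbb C$ onto the disc $\{|z|\le A/\tau_k\}$. This projection is $1$-Lipschitz in both the point and the radius. For $U\in\mathcal S_M$, put $\tilde m_k=\Theta_k(m_k)$, with $m_k$ as in (13). The family $\tilde m$ is symmetric, and (14) gives, for large $L$,
$$|\tilde m_{k+e}-\tilde m_k|\le\frac C{\langle k\rangle\tau_k^2}\le\frac A{\langle k\rangle\tau_k}.$$

By Lemma 7, the map $U\mapsto\mathcal G\tilde m$ sends $\mathcal S_M$ into itself. It is continuous, because each component is continuous and the $\ell^2$ tails are uniformly small. Schauder's theorem gives $U\in\mathcal S_M$ with
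$$U=\mathcal G\tilde m.$$

It remains to show that $\tilde m_k=Q_k$ for $k\ne0$. We prove by induction on $j$ that
$$\frac\alpha{L+j}\le a_j(t)\le\frac\beta{L+j}\qquad\text{for all }t. \tag{16}$$
This holds for $j=0$. Assume it for $j$, and put $n=L+j$. For $k\in D_j$ we have $n\le\tau_k<n+1$, so (15) gives
$$|m_k|\le\beta/n+Cn^{-2}\le A/\tau_k$$
at all times. Therefore
$$\tilde m_k=m_k\qquad(k\in D_j). \tag{17}$$

Insert (15), for both $k$ and $-k$, into (9). Since $a_j(t)$ is real,
$$U_k(t)=a_j(t)W_k(t)+O(|k|^{-1}n^{-2})\qquad(k\in D_j).$$
Summing $U_kU_{-k}$ over $D_j$ yields, uniformly in $t$,
$$a_{j+1}=a_j-\sigma_ja_j^2+O(n^{-3}).$$
For large $L$, the map $a\mapsto a-\sigma_ja^2$ is increasing on $[0,\beta/L]$. By Lemma 6 and the choice of $\alpha$ and $\beta$,
$$\frac\alpha n-\frac\alpha{2n^2}-\frac C{n^3}\le a_{j+1}\le\frac\beta n-\frac{2\beta}{n^2}+\frac C{n^3}.$$
Since $\frac1{n+1}=\frac1n-\frac1{n^2}+O(n^{-3})$, this proves (16) for $j+1$, provided $L$ exceeds a constant independent of $j$.

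Letting $j\to\infty$ in (13) and (16) gives $Q_0(t)=a_0$ for all $t$. Thus $m_k=Q_k$. By (17), $U=\mathcal GQ$. So (8) defines a mean-zero time-periodic weak solution $u\in C(\mathbb R;L^2)$ of (2).

Furthermore,
$$\sum_{|l|\ge4^j}|U_l(t)|^2\ge\Big|\sum_{|l|\ge4^j}U_l(t)U_{-l}(t)\Big|=a_j(t)\ge\frac\alpha{L+j}.$$
Hence $u(t)\notin H^s$ for every $t$ and every $s>0$.

### 4.4. Lorentz bounds and non-uniqueness

Let $f_j=P_jU(\cdot,t)$, and let $d(x)$ be the distance on $\mathbb T^2$ from $x$ to $(\gamma(t),0)$. We have
$$d(x)\le C\big(|e^{i(x_1-\gamma(t))}-1|+|e^{ix_2}-1|\big).$$
Plancherel's theorem and the first two bounds in (12) therefore give
$$\|(1+2^jd)f_j\|_2\le\frac C{L+j}.$$
Since $\|(1+2^jd)^{-1}\|_4\le C2^{-j/2}$, the inequalities of Hölder and Bernstein yield
$$2^{j/2}\|f_j\|_{4/3}+2^{-j/2}\|f_j\|_4\le\frac C{L+j}.$$
The $J$-method of real interpolation, with $(L^{4/3},L^4)_{1/2,q}=L^{2,q}$ [BS, Chapter 5], now gives for $1<q\le2$
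$$\Big\|\sum_{j\ge J}f_j\Big\|_{L^{2,q}}\le C_q\Big(\sum_{j\ge J}(L+j)^{-q}\Big)^{1/q}\le C_q(L+J)^{1/q-1}.$$
This bound is uniform in $t$, and each $f_j$ is continuous in $t$. So $u\in C(\mathbb R;L^{2,q})$, with the stated norm bound.

Let $v$ be the Leray solution with datum $u(0)$. By the classical two-dimensional theory (see [K]), $v\in C([0,\infty);L^2)$, $v$ is smooth for $t>0$, and $t^{1/4}\|v(t)\|_4\to0$ as $t\to0$. Heat kernel estimates and the inequality $\|f\|_{L^{2,1}}\le C\|f\|_{4/3}^{1/2}\|f\|_4^{1/2}$ give
$$\|v(t)-e^{t\Delta}u(0)\|_{L^{2,1}}\le C\int_0^t(t-s)^{-3/4}\|v(s)\|_2\|v(s)\|_4\,ds\longrightarrow0\qquad(t\to0).$$
Thus $v\in C([0,\infty);L^{2,q})$ for $1<q\le2$. By embedding, both $u$ and $v$ belong to this class for all $q>1$. They have the same datum, but $u(t)\ne v(t)$ for every $t>0$, because $v(t)$ is smooth and $u(t)$ is not. This proves Theorem C. ∎
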